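\documentclass[a4paper]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newcommand{\abs}[1]{\left| #1 \right|}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\Prob}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HI}{H_{\mathrm{I}}}
\newcommand{\HII}{H_{\mathrm{II}}}

\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newenvironment*{proof}{\begin{trivlist}\item[]
\noindent\textbf{Proof:}}{$\Box$\par\end{trivlist}}
\newenvironment*{proof*}[1]{\begin{trivlist}\item[]
\noindent\textbf{Proof of #1:}}{$\Box$\par\end{trivlist}}

\title{Shannon's Theorem on Locally Compact Groups: \\
A Solution of Derriennic's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  Let $W_n$ be a random walk on a locally compact group and let
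  $\rho_n$ be its density at time $n$. In 1986, Derriennic asked
  whether $-n^{-1}\log\rho_n(W_n)$ converges almost surely to the
  entropy of the walk, as it does on countable groups. Forghani and
  Tiozzo identified the lower limit for bounded densities. We prove
  that the limit exists, almost surely and in $L^1$, whenever the
  differential entropies are finite. More generally, for an arbitrary
  spread-out walk, a finite almost sure limit exists if and only if
  two smoothed entropies of a single step are finite. The proof
  replaces the densities by one universal code, whose length is
  exactly subadditive on the group, and returns to the densities by
  inequalities of the Shannon-Fano and Barron types. The same code
  yields a Shannon theorem for smoothed products of stationary ergodic
  steps and removes the moment assumption from the strip criterion for
  the Poisson boundary. Examples on the real line and on the affine
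  group show that each of the two entropy conditions can fail.
\end{abstract}

\section{Preliminaries and main results}
\label{secIntroduction}

By a theorem of Derriennic \cite{Derriennic80} and Kaimanovich and
Vershik \cite{KaimanovichVershik83}, a random walk $W_n$ on a countable
group, with a step distribution $\mu$ of finite entropy, satisfies
\begin{align}
  \label{Discrete}
  \lim_{n\to\infty}\frac{1}{n}\left[-\log\mu^{*n}(W_n)\right]=h(\mu)
\end{align}
almost surely and in $L^1$, where $h(\mu)$ is the asymptotic entropy.
This statement, called Shannon's theorem for random walks, underlies
the entropy method of identifying Poisson boundaries
\cite{Kaimanovich00}. It follows from Kingman's subadditive ergodic
theorem \cite{Kingman68} and the inequality
$\mu^{*(n+l)}(xy)\ge\mu^{*n}(x)\mu^{*l}(y)$. For densities this
inequality is false. Derriennic, who developed the entropy theory of
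random walks on locally compact groups, asked whether (\ref{Discrete})
nevertheless extends to that setting \cite[p.~278]{Derriennic86}; see
also \cite[Section 1.1]{ForghaniTiozzo22}.

Kaimanovich and Woess \cite{KaimanovichWoess02} settled the case in
which a compact open subgroup reduces the walk to a Markov chain on a
countable set. For general groups, the best result known to us is the
weak Shannon theorem of Forghani and Tiozzo
\cite[Theorem 1.1]{ForghaniTiozzo22}. It says that if $\mu$ has a
bounded density and all its convolution powers have finite
differential entropy, then the analogue of (\ref{Discrete}) holds
almost surely with the limit replaced by the lower limit.

In this paper we answer Derriennic's question affirmatively and we
determine exactly which spread-out walks obey Shannon's theorem. We
work in the following setting:
\begin{enumerate}
\item $G$ is a locally compact second countable Hausdorff group, $m$
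  is a left Haar measure, and $\Delta$ is the modular function,
  $m(Ag)=\Delta(g)m(A)$. We fix a compact symmetric neighborhood $U$
  of the identity, normalize $m(U)=1$, and write $\omega$ for the
  restriction of $m$ to $U$. Logarithms are natural and
  $\log^+x=\max\{\log x,0\}$.
\item The density of a probability measure $\nu$ on $G$ is a Borel
  function $\rho:G\to[0,\infty]$ such that $m(\rho=\infty)=0$ and
  $d\nu=\rho\,dm$ on the set $\{\rho<\infty\}$. Thus $\rho$ is
  infinite on the singular part of $\nu$. The differential entropy is
  $H(\nu)=-\int\log\rho\,d\nu$, whenever the integral is defined.
\item The steps $(X_i)_{i\in\mathbb{Z}}$ are independent with
  distribution $\mu$, and $W_n=X_1\cdots X_n$. Measure $\mu$ is spread
  out if $\mu^{*k}$ is not singular to $m$ for some $k\ge1$. Denoting
  by $\rho_n$ the density of $\mu^{*n}$, we define the pointwise and
  the expected entropy,
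  \begin{align}
    J_n=-\log\rho_n(W_n),\qquad H_n=H(\mu^{*n})=\E J_n .
  \end{align}
\item A $\mu$-boundary $(B,\lambda)$ is a standard Borel $G$-space $B$
  with a random point $\xi=\xi(X_1,X_2,\ldots)$ of distribution
  $\lambda$ such that $\xi=X_1\xi(X_2,X_3,\ldots)$ almost surely. Its
  Furstenberg entropy is
  \begin{align}
    h_\mu(\lambda)=\E\iota(X_1,\xi)\in[0,\infty],
    \qquad
    \iota(g,b)=\log\frac{d(g\lambda)}{d\lambda}(b).
  \end{align}
  A bounded Borel function $F$ is $\mu$-harmonic if $F(g)=\int
  F(gx)\,d\mu(x)$ for all $g$. For spread-out $\mu$, the Poisson
  boundary is the $\mu$-boundary for which every such function has the
  form $F(g)=\int\psi(gb)\,d\lambda(b)$ with $\psi$ bounded. Its
  Furstenberg entropy is denoted by $h(\mu)$.
\end{enumerate}

The entropy $H(\mu)$ of a step does not decide whether Shannon's
theorem holds. The deciding quantities are these:
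\begin{definition}[smoothed entropies]
  The one-sided and the two-sided smoothed entropy of $\mu$ are,
  respectively,
  \begin{align}
    \HI=H(\omega*\mu),\qquad \HII=H(\omega*\mu*\omega).
  \end{align}
\end{definition}
The density of $\omega*\mu*\omega$ is at most $1$, so
$\HII\in[0,\infty]$. If $\HII<\infty$ then $\HI$ is defined and belongs
to $[-\infty,\infty)$, see Lemma \ref{theoMoments}. For a countable
group and a one-point set $U$, both quantities equal the Shannon
entropy of $\mu$.

Our main result covers all spread-out walks.
\begin{theorem}
  \label{theoMain}
  Let $\mu$ be spread out.
  \begin{enumerate}
  \item[(i)] If $\HII=\infty$ then $\limsup_{n}J_n/n=\infty$ almost
    surely.
  \item[(ii)] If $\HII<\infty$ then $h(\mu)<\infty$ and $J_n/n\to
    h(\mu)$ in probability. Moreover, almost surely,
    \begin{align}
      \label{Limits}
      \limsup_{n\to\infty}\frac{J_n}{n}=h(\mu),
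      \qquad
      \liminf_{n\to\infty}\frac{J_n}{n}=
      \begin{cases}
        h(\mu), & \HI>-\infty,\\
        -\infty, & \HI=-\infty.
      \end{cases}
    \end{align}
  \end{enumerate}
  Hence $J_n/n$ has a finite almost sure limit if and only if $\HI$ and
  $\HII$ are finite, and then the limit is $h(\mu)$.
\end{theorem}
In particular, the criterion does not depend on $U$. It is satisfied
by every spread-out measure with a finite first moment on a compactly
generated group, even if no $H_n$ is finite. When the differential
entropies are finite, as in Derriennic's question, we obtain both
modes of convergence known from the countable case.
\begin{theorem}
  \label{theoDerriennic}
  Suppose that $\mu^{*k}$ is not singular and that $H_s$ is finite for
  some $s\ge2k+1$. Then
  \begin{align}
    \lim_{n\to\infty}\frac{1}{n}\left[-\log\rho_n(W_n)\right]=h(\mu)
  \end{align}
  almost surely and in $L^1$. For absolutely continuous $\mu$, it
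  suffices that $H_3$ is finite.
\end{theorem}

The method comes from the work of D\k{e}bowski on Hilberg exponents
\cite{Debowski15}. To study the pointwise information of a stationary
measure, he replaced the measure by the code $2^{-K(\cdot|F)}$, where
$K$ is prefix-free Kolmogorov complexity and the oracle $F$ describes
the measure. This code satisfies structural inequalities at every
point, which the measure does not. Conclusions about the code are then
transferred to the measure, at a logarithmic cost, by Shannon-Fano
coding in one direction and Barron's inequality \cite{Barron85} in the
other. The structural inequality relevant to our problem is
$K(xy|F)\le K(x|F)+K(y|F)+O(1)$. Points of a continuous group have no
finite descriptions, so we construct a substitute for $K$. It is a
single function $L$ on $G$ which is subadditive, satisfies the Kraft
inequality for the Haar measure, and satisfies the Shannon-Fano bound
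for all measures $\omega*\mu^{*n}*\omega$. Kingman's theorem applies to
$L(W_n)$. The remaining work is to show that a spread-out walk
supplies the two smoothing factors $\omega$ by itself.

Several ingredients have precedents. Markov's inequality and the
Borel-Cantelli lemma are applied to likelihood ratios as in
\cite{AlgoetCover88,ForghaniTiozzo22}. On countable groups, entropy was
represented as a rate of escape in the Green metric by Blach\`ere,
Ha\"issinsky, and Mathieu \cite{BHM08}, and as the growth rate of a
weight with a summable inverse by Anderson-Sackaney, de Laat, Samei,
and Wiersma \cite{ALSW24}. The latter authors also compare growth
rates of weights with $\lim_nH_n/n$ on locally compact groups
\cite{ALSW26}. Functions that dominate their own convolution square,
such as our code, are familiar in the theory of weighted group
algebras \cite{Kuznetsova08}.

The construction of the code does not use independence. Hence, if we
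keep the smoothing, we need neither independent steps nor densities.
\begin{theorem}
  \label{theoStationary}
  Let the steps $(X_i)$ form a stationary ergodic process with an
  arbitrary marginal distribution $\mu$ such that $\HII<\infty$. Let
  $u$ and $v$ have distribution $\omega$ and be independent of each
  other and of the steps. Let $r_n$ be the density of $uW_nv$. Then
  $-n^{-1}\log r_n(uW_nv)$ converges to a finite constant almost surely
  and in $L^1$.
\end{theorem}
When the steps are letters of an alphabet and $G$ is the free group on
that alphabet, this is the Shannon-McMillan-Breiman theorem.

The paper is organized as follows. Section \ref{secCode} constructs the
code and proves Theorem \ref{theoStationary}. Section \ref{secWalk}
compares the code with the densities $\rho_n$. Section
\ref{secBoundary} identifies the limit, which completes the proofs of
Theorems \ref{theoMain} and \ref{theoDerriennic}, and derives criteria
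for the Poisson boundary. Section \ref{secExamples} gives examples of
all three cases of Theorem \ref{theoMain}.

\section{Universal code}
\label{secCode}

By a code we mean a Borel function $P:G\to[0,\infty]$ that satisfies
the Kraft inequality $\int P\,dm\le1$. We identify a nonnegative
function $P$ with the measure $P\,dm$. Convolutions of functions $P,R$
and a measure $\nu$ are then given at every point by
\begin{gather}
  (P*R)(g)=\int P(x)R(x^{-1}g)\,dm(x),
  \qquad
  (\nu*P)(g)=\int P(x^{-1}g)\,d\nu(x),
  \\
  \label{RightConvolution}
  (P*\nu)(g)=\int P(gx^{-1})\Delta(x)^{-1}\,d\nu(x).
\end{gather}

The letter $C$ denotes finite positive constants, which may change from
place to place. Similarly, $D_n$ denotes error terms, by which we mean
nonnegative random variables with $\sup_n\E e^{D_n}<\infty$. By
Markov's inequality and the Borel-Cantelli lemma,
\begin{align}
  \label{Error}
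  \sup_n\E D_n<\infty,
  \qquad
  D_n\le2\log n\quad\text{for all large $n$, almost surely.}
\end{align}
If $Y_n\ge0$ and $\sup_n\E Y_n<\infty$ then $\log^+Y_n$ is an error
term. This gives the following form of Barron's inequality.
\begin{lemma}
  \label{theoBarron}
  If random elements $Z_n$ have densities $r_n$ and $P$ is a code, then
  almost surely
  \begin{align}
    -\log r_n(Z_n)\le-\log P(Z_n)+D_n.
  \end{align}
\end{lemma}
\begin{proof}
  Put $Y_n=P(Z_n)/r_n(Z_n)$ if $r_n(Z_n)<\infty$ and $Y_n=0$ otherwise.
  Then $\E Y_n\le\int P\,dm\le1$, and we take $D_n=\log^+Y_n$.
\end{proof}

The next theorem provides the substitute for Kolmogorov complexity.
The sequence $(\nu_n)$ plays the part of the oracle.
\begin{theorem}
  \label{theoCode}
  For any probability measures $\nu_1,\nu_2,\ldots$ on $G$, there is a
  code $S:G\to(0,1]$ whose length $L=-\log S$ is bounded on compact
  sets and which satisfies
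  \begin{align}
    \label{Subadditive}
    L(xy)&\le L(x)+L(y)\quad\text{for all $x,y\in G$},
    \\
    \label{Subconvolutive}
    S*S&\le S,
    \\
    \label{ShannonFano}
    \one_K*\nu_n*\one_K&\le C_Kn^2S
    \quad\text{for all compact $K\subset G$ and $n\ge1$},
  \end{align}
  where $C_K<\infty$ does not depend on $n$.
\end{theorem}
\begin{proof}
  The set $U^2$ is covered by some finite number $a$ of left translates
  of $U$. Hence $m(U^{n+1})\le a\,m(U^n)$ and $m(U^n)\le a^n$. Put
  \begin{align*}
    c=\frac{1}{2a},\qquad \varphi=\sum_{n=1}^\infty c^n\one_{U^n}.
  \end{align*}
  Then $\varphi$ is a code and $c\one_U\le\varphi\le1$. Call a function
  $P$ left regular if $P(ug)\ge cP(g)$ for all $u\in U$ and $g\in G$,
  and right regular if $P(gu)\ge cP(g)$ for all such $u$ and $g$.
  Function $\varphi$ has both properties. If $R$ is right regular then
  so are $P*R$ and $\nu*R$. If $P$ is left regular then so is $P*R$,
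  because left invariance of $m$ gives $(P*R)(ug)=\int
  P(ux)R(x^{-1}g)\,dm(x)$. Note that the constant $c$ is unchanged by
  these operations.

  Let $\nu_0$ be a probability measure of full support and define
  \begin{align*}
    \kappa=\frac{\nu_0}{4}+\sum_{n=1}^\infty\frac{\nu_n}{4n^2},
    \qquad
    q=\varphi*(\kappa*\varphi),
    \qquad
    S_0=\sum_{j=1}^\infty\frac{q^{*j}}{8j^2}.
  \end{align*}
  Since $\kappa(G)\le1$, all $q^{*j}$ are codes bounded by $1$. They are
  left and right regular. Hence $S_0$ has these properties as well. We
  have $(\kappa*\varphi)(g)\ge c\,\kappa(gU)>0$, so $S_0$ is positive
  everywhere. By regularity, it is bounded away from zero on compact
  sets. Further,
  \begin{align*}
    \sum_{i=1}^{j-1}\frac{1}{i^2(j-i)^2}
    =\frac{1}{j^2}\sum_{i=1}^{j-1}
    \left(\frac{1}{i}+\frac{1}{j-i}\right)^2\le\frac{8}{j^2},
  \end{align*}
  so $S_0*S_0\le S_0$ at every point. Consequently,
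  \begin{align*}
    S_0(xy)\ge(S_0*S_0)(xy)\ge\int_US_0(xu)S_0(u^{-1}y)\,dm(u)
    \ge c^2S_0(x)S_0(y).
  \end{align*}
  Thus $S=c^2S_0$ satisfies (\ref{Subadditive}) and
  (\ref{Subconvolutive}).

  Since $\omega\le\varphi/c$, we have $\omega*\nu_n*\omega\le
  4c^{-2}n^2q\le Cn^2S$. Covering $K$ by finitely many sets $x_iU$, and
  also by finitely many sets $Uy_j$, we get
  \begin{align*}
    \one_K\le\sum_i\delta_{x_i}*\omega,
    \qquad
    \one_K\le\sum_j\Delta(y_j)\,\omega*\delta_{y_j}.
  \end{align*}
  Now (\ref{ShannonFano}) follows, because by (\ref{Subadditive}),
  \begin{align*}
    \Delta(y)(\delta_x*S*\delta_y)(g)=S(x^{-1}gy^{-1})
    \le e^{L(x)+L(y)}S(g).
  \end{align*}
\end{proof}

\begin{definition}[universal code]
  A code $S$ with the properties listed in Theorem \ref{theoCode} is
  called universal for the sequence $(\nu_n)$.
\end{definition}
By interleaving two sequences, we obtain a code that is universal for
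both.

Next we express the smoothed entropies as moment conditions. Fix a
compact symmetric neighborhood $V$ of the identity with $V^3\subset
U$. Let $d\tilde\mu=\Delta^{-1}d\mu$ and
\begin{align}
  N_U(x)=\log^+\tilde\mu(U^2x),\qquad N_V(x)=\log^+\tilde\mu(V^2x).
\end{align}
These functions are finite, since $\tilde\mu$ is finite on compact
sets.
\begin{lemma}
  \label{theoMoments}
  Let $S$ be universal for a sequence with $\nu_1=\mu$. Then:
  \begin{enumerate}
  \item[(i)] $\HII<\infty$ if and only if $\E L(X_1)<\infty$.
  \item[(ii)] Suppose that $\HII<\infty$. Then
    $\HI\in[-\infty,\infty)$. If $\HI>-\infty$ then $\E
    N_V(X_1)<\infty$. If $\E N_U(X_1)<\infty$ then $\HI>-\infty$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $u$, $v$, and $X_1$ be independent, where $u$ and $v$ have
  distribution $\omega$.
  \begin{enumerate}
  \item[(i)] Let $r$ be the density of $Z=uX_1v$. By
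    (\ref{ShannonFano}) and Lemma \ref{theoBarron},
    \begin{align*}
      L(Z)-C\le-\log r(Z)\le L(Z)+D_1.
    \end{align*}
    The claim follows since $\abs{L(Z)-L(X_1)}\le2\sup_UL$ by
    (\ref{Subadditive}).
  \item[(ii)] By (\ref{RightConvolution}), the density of $uX_1$ is
    $f(g)=\tilde\mu(Ug)$. By Lemma \ref{theoBarron}, $-\log f(uX_1)$ is
    bounded above by the integrable variable $L(uX_1)+D_1$. Hence $\HI$
    is defined, $\HI<\infty$, and $\HI>-\infty$ holds if and only if
    $\E\log^+f(uX_1)<\infty$. We have $Uux\subset U^2x$ for $u\in U$
    and $V^2x\subset Uux$ for $u\in V$. Therefore
    \begin{align*}
      m(V)\E N_V(X_1)\le\E\log^+f(uX_1)\le\E N_U(X_1).
    \end{align*}
  \end{enumerate}
\end{proof}

Suppose that the steps are stationary and ergodic and that
$\HII<\infty$. By (\ref{Subadditive}), Lemma \ref{theoMoments}, and
Kingman's theorem, there is a finite constant $\ell$ such that
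\begin{align}
  \label{Drift}
  \lim_{n\to\infty}\frac{L(W_n)}{n}=\ell
  \quad\text{almost surely and in $L^1$.}
\end{align}
This already gives the result for smoothed products.
\begin{proof*}{Theorem \ref{theoStationary}}
  Let $S$ be universal for the distributions of $W_n$ and put
  $Z_n=uW_nv$. By (\ref{ShannonFano}) and Lemma \ref{theoBarron}, almost
  surely
  \begin{align*}
    L(Z_n)-2\log n-C\le-\log r_n(Z_n)\le L(Z_n)+D_n.
  \end{align*}
  Since $\abs{L(Z_n)-L(W_n)}\le2\sup_UL$, it remains to apply
  (\ref{Error}) and (\ref{Drift}).
\end{proof*}

We close this section with a lemma that lets the code absorb an
arbitrary step, on either side, at a cost that depends on that step
only. Absorption on the right is the reason for requiring
(\ref{Subconvolutive}).
\begin{lemma}
  \label{theoAbsorb}
  There is a Borel function $T$ with $0\le T\le C(1+L+N_V)$ such that
  the measure $d\theta=e^{-T}d\mu$ satisfies $\theta*S\le S$ and
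  $S*\theta\le S$.
\end{lemma}
\begin{proof}
  For an integer $t\ge1$, let $G_t=\{x:t-1\le L(x)+N_V(x)<t\}$ and let
  $\mu_t$ be the restriction of $\mu$ to $G_t$. The constants below do
  not depend on $t$. From $S(x^{-1}g)\le e^{L(x)}S(g)$ we get
  $\mu_t*S\le e^tS$.

  By (\ref{RightConvolution}), $(\one_V*\mu_t)(g)=\tilde\mu(Vg\cap
  G_t)$. If this is nonzero, pick $x\in Vg\cap G_t$. Then $Vg\subset
  V^2x$ and $L(g)\le t+\sup_VL$. Hence
  \begin{align*}
    (\one_V*\mu_t)(g)\le\tilde\mu(V^2x)\le e^t\le Ce^{2t}S(g).
  \end{align*}
  Moreover, $(S*\one_V)(g)=\int_VS(gv)\,dm(v)\ge S(g)\int_VS\,dm$.
  Combining these bounds with (\ref{Subconvolutive}), we obtain
  \begin{align*}
    S*\mu_t\le C\,S*\one_V*\mu_t\le Ce^{2t}S*S\le C_0e^{2t}S
  \end{align*}
  for a constant $C_0\ge1$. Put $T=3t+\log C_0$ on $G_t$ and sum over
  $t$, using $\sum_{t\ge1}e^{-t}\le1$.
\end{proof}

\section{The underlying random walk}
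\label{secWalk}

From now on the steps are independent, $\mu^{*k}$ is not singular, and
$S$ is universal for the sequence $(\mu^{*n})$. In this section we
prove Theorems \ref{theoMain} and \ref{theoDerriennic} with $h(\mu)$
replaced by the constant $\ell$ of (\ref{Drift}). One half of the
comparison between $J_n$ and $L(W_n)$ is immediate from Lemma
\ref{theoBarron}:
\begin{align}
  \label{Upper}
  J_n\le L(W_n)+D_n.
\end{align}

For the other half, we locate blocks of steps that act as smoothing.
Choose a compact set $K$ and a constant $C$ so that the set $M=\{g\in
K:\rho_k(g)\le C\}$ has probability $p=\mu^{*k}(M)>0$. Let $\alpha$ be
the restriction of $\mu^{*k}$ to $M$. Then $\alpha\le C\one_K$, so
(\ref{ShannonFano}) gives
\begin{align}
  \label{Blocks}
  \alpha*\mu^{*l}*\alpha\le Cl^2S,\qquad l\ge1.
\end{align}
Define the events $\Gamma_i=\{X_{i+1}\cdots X_{i+k}\in M\}$. We will
apply (\ref{Blocks}) between the first and the last of these events and
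treat the remaining steps by Lemma \ref{theoAbsorb}.
\begin{lemma}
  \label{theoLower}
  We have $n^{-1}(L(W_n)-J_n)^+\to0$ in probability. If $\E
  L(X_1)<\infty$ and $\E N_V(X_1)<\infty$, the convergence is almost
  sure.
\end{lemma}
\begin{proof}
  For $i,j\ge0$ with $i+j+2k<n$, put
  \begin{align*}
    R_{ijn}=\one_{\Gamma_i\cap\Gamma_{n-j-k}}
    \exp\left(-\sum_{l=1}^iT(X_l)-\sum_{l=n-j+1}^nT(X_l)\right).
  \end{align*}
  By independence, the measure $A\mapsto\E[R_{ijn}\one_A(W_n)]$ equals
  \begin{align*}
    \theta^{*i}*\alpha*\mu^{*(n-i-j-2k)}*\alpha*\theta^{*j}.
  \end{align*}
  By (\ref{Blocks}) and Lemma \ref{theoAbsorb}, it is at most $Cn^2S$.
  Hence, with the convention $0\cdot\infty=0$,
  \begin{align*}
    \E\left[R_{ijn}\frac{\rho_n(W_n)}{S(W_n)}\right]
    \le Cn^2\int\rho_n\,dm\le Cn^2.
  \end{align*}
  Let $R_n=\max_{i,j}R_{ijn}$. As there are at most $n^2$ pairs
  $(i,j)$, the variables $n^{-4}R_n\rho_n(W_n)/S(W_n)$ have bounded
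  expectations. Thus, on the event $R_n>0$,
  \begin{align}
    \label{Lower}
    L(W_n)-J_n\le-\log R_n+4\log n+D_n.
  \end{align}

  Let $\sigma$ be the least $i\ge0$ for which $\Gamma_i$ occurs and let
  $\sigma_n$ be the least $j\ge0$ for which $\Gamma_{n-j-k}$ occurs.
  Recall that the steps are indexed by $\mathbb{Z}$. These variables
  are almost surely finite and $\Prob(\sigma_n\ge jk)\le(1-p)^j$. By the
  Borel-Cantelli lemma, $\sigma_n\le\sqrt n$ for all large $n$.
  Consequently, almost surely for all large $n$,
  \begin{align*}
    -\log R_n\le\sum_{l=1}^{\sigma}T(X_l)+\Theta_n,
    \qquad
    \Theta_n=\sum_{l=n-\sigma_n+1}^nT(X_l).
  \end{align*}
  The first sum is finite and does not depend on $n$. The variables
  $\Theta_n$ are finite and identically distributed, so $\Theta_n/n\to0$
  in probability. Under the additional hypotheses we have $\E
  T(X_1)<\infty$, and the strong law of large numbers gives, for large
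  $n$,
  \begin{align*}
    \Theta_n\le\sum_{1\le l\le n}T(X_l)
    -\sum_{1\le l\le n-\sqrt n}T(X_l)=o(n)
  \end{align*}
  almost surely. Both claims now follow from (\ref{Lower}) and
  (\ref{Error}).
\end{proof}

To see that the two moment conditions are necessary, we show that a
single unusual step moves $J_n$ up or down.
\begin{lemma}
  \label{theoSingleStep}
  For $n\ge2k+1$, let $\Phi_n=\Gamma_{n-2k-1}\cap\Gamma_{n-k}$. Then
  almost surely
  \begin{align}
    \label{StepUp}
    \one_{\Phi_n}L(X_{n-k})&\le J_n^++D_n,
    \\
    \label{StepDown}
    N_U(X_n)&\le J_n^-+L(W_{n-1})+D_n,
  \end{align}
  where $J_n^\pm=\max\{\pm J_n,0\}$.
\end{lemma}
\begin{proof}
  Let $Z=X_{n-2k}\cdots X_n$. The distribution of $Z$ on the event
  $\Phi_n$ is $\alpha*\mu*\alpha\le CS$, and the pair
  $(Z,\one_{\Phi_n})$ is independent of $W_{n-2k-1}$. By left invariance
  of $m$,
  \begin{align*}
    \E\left[\one_{\Phi_n}\frac{\rho_n(W_n)}{S(Z)}\right]
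    \le C\E\int\rho_n(W_{n-2k-1}z)\,dm(z)\le C.
  \end{align*}
  Hence $L(Z)\le J_n+D_n$ on $\Phi_n$. On this event we also have
  $X_{n-k}\in K^{-1}ZK^{-1}$, so $L(X_{n-k})\le L(Z)+C$. This proves
  (\ref{StepUp}).

  For the second claim, consider the code $P=S*\mu$. If $x\in U^2X_n$
  then $X_nx^{-1}\in U^2$. Thus (\ref{RightConvolution}) and
  (\ref{Subadditive}) give
  \begin{align*}
    P(W_n)\ge\int_{U^2X_n}S(W_{n-1}X_nx^{-1})\,d\tilde\mu(x)
    \ge C^{-1}S(W_{n-1})\tilde\mu(U^2X_n).
  \end{align*}
  By Lemma \ref{theoBarron}, $J_n\le
  L(W_{n-1})-\log\tilde\mu(U^2X_n)+D_n$, which implies
  (\ref{StepDown}).
\end{proof}

Now we can describe the limits of $J_n/n$.
\begin{theorem}
  \label{theoWalk}
  \begin{enumerate}
  \item[(i)] If $\HII=\infty$ then $\limsup_nJ_n/n=\infty$ almost
    surely.
  \item[(ii)] If $\HII<\infty$ then $J_n/n\to\ell$ in probability, and
    (\ref{Limits}) holds almost surely with $\ell$ in place of $h(\mu)$.
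  \item[(iii)] If $H_s$ is finite for some $s\ge2k+1$ then $\HI$ and
    $\HII$ are finite and $J_n/n\to\ell$ almost surely and in $L^1$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  We use a consequence of the second Borel-Cantelli lemma: if $Y_j\ge0$
  are independent and identically distributed with infinite mean then
  $\limsup_jY_j/j=\infty$ almost surely.
  \begin{enumerate}
  \item[(i)] When $n$ runs over the multiples of $2k+1$, the variables
    $\one_{\Phi_n}L(X_{n-k})$ are independent and identically
    distributed. Since $\Phi_n$ is independent of $X_{n-k}$, their mean
    is $p^2\E L(X_1)$, which is infinite by Lemma \ref{theoMoments}. The
    claim follows from (\ref{StepUp}) and (\ref{Error}).
  \item[(ii)] By (\ref{Upper}) and (\ref{Drift}),
    $\limsup_nJ_n/n\le\ell$ almost surely. Together with Lemma
    \ref{theoLower}, this gives $J_n/n\to\ell$ in probability. Some
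    subsequence then converges almost surely, so the upper limit equals
    $\ell$. If $\HI>-\infty$, the lower limit equals $\ell$ by Lemmas
    \ref{theoMoments} and \ref{theoLower}. If $\HI=-\infty$ then $\E
    N_U(X_1)=\infty$ by Lemma \ref{theoMoments}. Hence
    $\limsup_nN_U(X_n)/n=\infty$, and (\ref{StepDown}) and (\ref{Drift})
    yield $\liminf_nJ_n/n=-\infty$.
  \item[(iii)] Taking expectations at $n=s$, we get $\E L(X_1)<\infty$
    from (\ref{StepUp}) and then $\E N_U(X_1)<\infty$ from
    (\ref{StepDown}). By Lemma \ref{theoMoments}, $\HI$ and $\HII$ are
    finite, so $J_n/n\to\ell$ almost surely by (ii).

    For $n\ge s$, let $Z=X_{n-s+1}\cdots X_n$. Measure $\mu^{*s}$ is
    absolutely continuous because $H_s$ is finite. Therefore
    \begin{align*}
      \E\frac{\rho_n(W_n)}{\rho_s(Z)}
      \le\E\int\rho_n(W_{n-s}z)\,dm(z)\le1.
    \end{align*}
    Hence $J_n\ge-\log\rho_s(Z)-D_n$, so $\E J_n^-$ is bounded for $n\ge
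    s$. On the other hand, $J_n^+/n\le(L(W_n)+D_n)/n$ by (\ref{Upper}),
    and the right-hand side converges in $L^1$. Thus the variables
    $J_n/n$, $n\ge s$, are uniformly integrable and converge in $L^1$.
  \end{enumerate}
\end{proof}

\section{The Poisson boundary}
\label{secBoundary}

It remains to show that $\ell=h(\mu)$. We use two results of Derriennic
\cite[pp.~253 and 268]{Derriennic86}, which are also stated in
\cite[Sections 2 and 4]{ForghaniTiozzo22}:
\begin{enumerate}
\item[(D1)] If $\mu$ is absolutely continuous and all $H_n$ are finite
  then $H_n/n\to h(\mu)$.
\item[(D2)] Every $\mu$-boundary satisfies $h_\mu(\lambda)\le h(\mu)$.
  If $h(\mu)<\infty$, equality holds only for the Poisson boundary.
\end{enumerate}
We also need the standard fact that every $\mu$-boundary satisfies
\begin{align}
  \label{Birkhoff}
  \lim_{n\to\infty}\frac{\iota(W_n,\xi)}{n}=h_\mu(\lambda)
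  \quad\text{almost surely},
\end{align}
cf.\ \cite[Section 2.1]{ForghaniTiozzo22}. Let us recall why it holds
for spread-out $\mu$. We have $\lambda=\mu^{*n}*\lambda$ and the
singular part of $\mu^{*n}$ tends to zero. Hence $g\mapsto g\lambda$ is
continuous in total variation, and so $g\lambda\ll\lambda$ for all $g$
in the support of any $\mu^{*n}$. The chain rule gives
$\iota(W_n,\xi)=\sum_{l=1}^n\iota(X_l,\xi(X_l,X_{l+1},\ldots))$. The
summands form a stationary ergodic sequence, and their negative parts
are integrable since $\E e^{-\iota(X_1,\xi)}\le1$. Thus
(\ref{Birkhoff}) follows from Birkhoff's theorem.

Statement (D1) does not apply to $\mu$ directly. We therefore observe
the walk at stopping times that produce a bounded density and preserve
the harmonic functions. This device goes back to Willis \cite{Willis90}
and Kaimanovich, and it is used for a similar purpose in
\cite{ForghaniTiozzo22}.
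\begin{theorem}
  \label{theoIdentification}
  If $\mu$ is spread out and $\HII<\infty$ then $\ell=h(\mu)$.
\end{theorem}
\begin{proof}
  Divide the steps $X_1,X_2,\ldots$ into consecutive rounds by tossing
  independent fair coins. On tails, the round consists of one step and
  is a failure. On heads, it consists of $k$ steps, and it is a success
  if their product belongs to $M$ and a failure otherwise. Let $\tau_j$
  be the time at which the $j$-th successful round ends. Then
  $t=\E\tau_1<\infty$ and $\tau_j/j\to t$ almost surely. Moreover,
  $W_j'=W_{\tau_j}$ is a random walk with step distribution
  \begin{align*}
    \mu'=\sum_{i=0}^\infty\beta^{*i}*\frac{\alpha}{2},
    \qquad
    \beta=\frac{\mu+\mu^{*k}-\alpha}{2}.
  \end{align*}

  First we show that $h(\mu')=t\ell$. By Theorem \ref{theoWalk}(ii),
  $\ell$ does not depend on the choice of the universal code. So we may
  take $S$ universal for both $(\mu^{*n})$ and $((\mu')^{*n})$. By
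  (\ref{Subadditive}) and Wald's identity, $\E L(W_1')\le t\E
  L(X_1)<\infty$. Since $\alpha\le Cm$ and $m$ is left invariant, all
  powers of $\mu'$ have bounded densities. By (\ref{Upper}) applied to
  $\mu'$, their differential entropies are finite. Hence (D1) and
  Theorem \ref{theoWalk}(iii), both applied to $\mu'$, give
  \begin{align*}
    h(\mu')=\lim_{j\to\infty}\frac{H((\mu')^{*j})}{j}
    =\lim_{j\to\infty}\frac{L(W_{\tau_j})}{j}=t\ell.
  \end{align*}

  Next we compare the harmonic functions. Write $(A_\nu F)(g)=\int
  F(gx)\,d\nu(x)$ for bounded Borel $F$, and put $A=A_\mu$. We have
  $A_{\mu'}=(I-A_\beta)^{-1}A_{\alpha/2}$. Thus $A_{\mu'}F=F$ is
  equivalent to $(A+A^k)F=2F$. The latter follows from $AF=F$.
  Conversely, it implies
  \begin{align*}
    \|AF-A^kF\|_\infty
    &=2^{-n}\|(A-A^k)(A+A^k)^nF\|_\infty
    \\
    &\le2^{-n}\|F\|_\infty\sum_{i=0}^{n+1}
    \abs{\binom{n}{i}-\binom{n}{i-1}}\to0,
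  \end{align*}
  whence $AF=A^kF=F$. So $\mu$ and $\mu'$ have the same harmonic
  functions.

  Let $(B,\lambda)$ be the Poisson boundary of $\mu$. For bounded Borel
  $\psi$, the martingale convergence theorem gives
  $\psi(\xi)=\lim_j\int\psi(W_j'b)\,d\lambda(b)$. Hence $\xi$ is a
  function of the walk $(W_j')$. This function is equivariant by the
  strong Markov property at $\tau_1$, so $(B,\lambda)$ is a
  $\mu'$-boundary. It represents all $\mu'$-harmonic functions, so it is
  the Poisson boundary of $\mu'$. Applying (\ref{Birkhoff}) to both
  walks, we obtain
  \begin{align*}
    h(\mu')=\lim_{j\to\infty}\frac{\iota(W_{\tau_j},\xi)}{j}=t\,h(\mu).
  \end{align*}
  Therefore $h(\mu)=\ell$.
\end{proof}

\begin{proof*}{Theorems \ref{theoMain} and \ref{theoDerriennic}}
  Combine Theorems \ref{theoWalk} and \ref{theoIdentification}.
\end{proof*}

Theorem \ref{theoMain} has two corollaries for boundaries. The first is
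the conditional Shannon theorem, together with the resulting entropy
criterion. For a $\mu$-boundary $(B,\lambda)$, the conditional density
of $W_n$ given $\xi=b$ is $\rho_n(g)e^{\iota(g,b)}$. Accordingly, the
conditional pointwise entropy is $J_n^\xi=J_n-\iota(W_n,\xi)$.
\begin{corollary}
  \label{theoConditional}
  Let $\mu$ be spread out with $\HII<\infty$ and let $(B,\lambda)$ be a
  $\mu$-boundary.
  \begin{enumerate}
  \item[(i)] We have $J_n^\xi/n\to h(\mu)-h_\mu(\lambda)$ in
    probability, and almost surely if $\HI>-\infty$.
  \item[(ii)] Let $\eta$ be a random element independent of
    $(X_i)_{i\ge1}$ and let sets $A_n\subset G$ depend on $(\xi,\eta)$
    in a jointly measurable way. If $n^{-1}\log^+m(A_n)\to0$ in
    probability and $\limsup_n\Prob(W_n\in A_n)>0$ then $(B,\lambda)$ is
    the Poisson boundary.
  \end{enumerate}
\end{corollary}
\begin{proof}
  Claim (i) follows from Theorem \ref{theoMain}, (D2), and
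  (\ref{Birkhoff}). If $(B,\lambda)$ is not the Poisson boundary, then
  by (i) and (D2) there is $\epsilon>0$ such that
  $\Prob(J_n^\xi>2\epsilon n)\to1$. Integrating the conditional density
  over $A_n$, we get
  \begin{align*}
    \Prob\left(W_n\in A_n,\ J_n^\xi>2\epsilon n,\
      m(A_n)\le e^{\epsilon n}\right)\le e^{-\epsilon n}.
  \end{align*}
  Hence $\Prob(W_n\in A_n)\to0$, which proves (ii).
\end{proof}

The second corollary is the strip criterion, due to Kaimanovich
\cite{Kaimanovich00} for countable groups. Forghani and Tiozzo
\cite[Theorem 1.3]{ForghaniTiozzo22} proved it for spread-out measures
with a finite first moment, and they point out that their reduction to
bounded densities needs this moment. We assume only $\HII<\infty$,
which their hypothesis implies by Theorem \ref{theoMoment} below. The
deduction from Corollary \ref{theoConditional} follows Kaimanovich.
\begin{corollary}
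  \label{theoStrip}
  Let $\mu$ be spread out with $\HII<\infty$ and let $\check\mu$ be the
  distribution of $X_1^{-1}$. Let $(B_+,\lambda_+)$ be a $\mu$-boundary
  and let $(B_-,\lambda_-)$ be a $\check\mu$-boundary. Let
  $\Sigma(b_-,b_+)\subset G$ be a jointly measurable equivariant family
  of sets that contain the identity with
  $\lambda_-\otimes\lambda_+$-probability $\pi>0$. Suppose that for some
  Borel function $\abs{\cdot}:G\to[0,\infty)$ and almost every
  $(b_-,b_+)$,
  \begin{align}
    \label{Strip}
    \frac{1}{n}\log^+m\{g\in\Sigma(b_-,b_+):\abs{g}\le\abs{W_n}\}\to0
    \quad\text{in probability.}
  \end{align}
  Then $(B_+,\lambda_+)$ is the Poisson boundary of $\mu$.
\end{corollary}
\begin{proof}
  Let $\xi\in B_+$ be the boundary point of $(X_1,X_2,\ldots)$ and let
  $\eta\in B_-$ be that of $(X_0^{-1},X_{-1}^{-1},\ldots)$. Shifting the
  steps by $n$ turns $(\eta,\xi)$ into $(W_n^{-1}\eta,W_n^{-1}\xi)$.
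  Hence $\Prob(W_n\in\Sigma(\eta,\xi))=\pi$ for all $n$. Let $d_n$ be
  the least number with $\Prob(\abs{W_n}\le d_n)\ge1-\pi/2$ and put
  $A_n=\{g\in\Sigma(\eta,\xi):\abs{g}\le d_n\}$. Then $\Prob(W_n\in
  A_n)\ge\pi/2$. Since also $\Prob(\abs{W_n}\ge d_n)\ge\pi/2$, condition
  (\ref{Strip}) forces $n^{-1}\log^+m(A_n)\to0$ almost surely. It
  remains to apply Corollary \ref{theoConditional}(ii).
\end{proof}
For instance, (\ref{Strip}) holds if $\abs{\cdot}$ is subadditive, the
strips have polynomial volume growth, and
$\E\log(1+\abs{X_1})<\infty$, because then $\log(1+\abs{W_n})=o(n)$
almost surely.

\section{Entropies for particular walks}
\label{secExamples}

In this section we show that all three cases of Theorem \ref{theoMain}
occur. We begin with sufficient conditions for convergence. The
definition of $N_U$ gives
\begin{align}
  \label{Modular}
  N_U(x)\le\log^+\Delta(x^{-1})+C.
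\end{align}
By Lemma \ref{theoMoments}, on a unimodular group the criterion of
Theorem \ref{theoMain} therefore reduces to $\HII<\infty$. On a general
group, a first moment suffices.
\begin{theorem}
  \label{theoMoment}
  Let $\abs{\cdot}:G\to[0,\infty)$ be a subadditive Borel function such
  that $m\{g:\abs{g}\le n\}\le Ce^{Cn}$ for all $n$ and
  $\E\abs{X_1}<\infty$. Then $\HII<\infty$. If also
  $\E\abs{X_1^{-1}}<\infty$ then $\HI$ is finite.
\end{theorem}
\begin{proof}
  The symmetric set $\{g:\abs{g}\le n,\ \abs{g^{-1}}\le n\}$ has positive
  measure for some $n$. By the Steinhaus theorem, its square is a
  neighborhood of the identity. Hence $\abs{\cdot}$ is bounded on
  compact sets. For large $b$, the function $P(g)=e^{-b(1+\abs{g})}$ is a
  code, and Lemma \ref{theoBarron} gives $\HII\le b\E\abs{X_1}+C$.
  Moreover, $\Delta(g)=m(Ug)\le Ce^{C\abs{g}}$, so the second claim
  follows from (\ref{Modular}) and Lemma \ref{theoMoments}.
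\end{proof}
This applies to the word length on any compactly generated group. It
includes measures with an atom, for which no $H_n$ is finite.

The second example shows that a bounded density and a finite entropy
$H(\mu)$ do not suffice, in contrast to the countable case. It rests on
the known fact that convolution can destroy finiteness of differential
entropy, cf.\ \cite{BobkovChistyakov15}. Let $(p_j)_{j\ge1}$ be a
probability vector of infinite entropy and, on $G=\mathbb{R}$, let
\begin{align}
  \label{exLine}
  d\mu=\sum_{j=1}^\infty\one_{[j,j+p_j)}\,dx.
\end{align}
\begin{theorem}
  For measure (\ref{exLine}), we have $H(\mu)=0$ and $\HII=\infty$.
\end{theorem}
\begin{proof}
  The density takes only the values $0$ and $1$, so $H(\mu)=0$. By
  (\ref{Subadditive}), $\abs{L(x)-L(j)}\le C$ for $x\in[j,j+1)$. Hence
  $\sum_jS(j)\le C\int S\,dx<\infty$, and the source coding inequality
  gives
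  \begin{align*}
    \infty=-\sum_jp_j\log p_j\le\sum_jp_jL(j)+\log\sum_jS(j)
    \le\E L(X_1)+C.
  \end{align*}
  Thus $\HII=\infty$ by Lemma \ref{theoMoments}.
\end{proof}
Here $\limsup_nJ_n/n=\infty$ almost surely, although $h(\mu)=0$ because
the group is abelian.

The third example requires a group that is not unimodular. Let $G$ be
the affine group of pairs $(a,b)\in(0,\infty)\times\mathbb{R}$ with the
product $(a,b)(a',b')=(aa',b+ab')$. The left Haar measure is
proportional to $a^{-2}\,da\,db$ and $\Delta(a,b)=1/a$. Consider the
absolutely continuous measure
\begin{align}
  \label{exAffine}
  \mu=\sum_{j=1}^\infty2^{-j}\,\omega*\delta_{x_j},
  \qquad x_j=(\exp(2^j),0).
\end{align}
\begin{theorem}
  For measure (\ref{exAffine}), we have $\HII<\infty$ and
  $\HI=-\infty$.
\end{theorem}
\begin{proof}
  Since $x_j^{-1}(a,b)x_j=(a,b\exp(-2^j))$, all sets $x_j^{-1}U^2x_jU$
  lie in one compact set $K'$. So the $j$-th component of
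  $\omega*\mu*\omega$ is supported on $x_jK'$. Lemma \ref{theoBarron}
  with the code $\sum_j2^{-j}\one_{x_jK'}/m(K')$ gives
  \begin{align*}
    \HII\le\sum_{j=1}^\infty2^{-j}j\log2+C<\infty.
  \end{align*}
  The $j$-th component of $\omega*\mu$ is supported on $U^2x_j$, whose
  measure is $m(U^2)\exp(-2^j)$. The code
  $\sum_j2^{-j}\one_{U^2x_j}/m(U^2x_j)$ gives in the same way
  \begin{align*}
    \HI\le\sum_{j=1}^\infty2^{-j}(j\log2-2^j)+C=-\infty.
  \end{align*}
\end{proof}
For this walk, $J_n/n$ converges in probability to the finite number
$h(\mu)$, whereas its lower limit is almost surely $-\infty$.

\end{document}
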